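\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blowup for the Boussinesq equations with vertical viscosity]
{Finite-time blowup for the two-dimensional Boussinesq equations with vertical viscosity and smooth forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional Boussinesq equations with viscosity in the vertical direction only and without thermal diffusion. We construct a body force and a heat source, both smooth and compactly supported in space and time, under which a fluid initially at rest develops a point singularity. The velocity and the temperature stay continuous but become unbounded in every H\"older space. The same is true if horizontal viscosity is added to the horizontal momentum equation.
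\end{abstract}

\maketitle

\section{Introduction}\label{S1}

\subsection{The model}
We consider buoyancy-driven flow in a vertical plane, with anisotropic viscosity and no thermal diffusion:
\begin{align}
&u_t+\mathbf u\cdot\nabla u+p_x=\nu_1u_{xx}+\nu_2u_{zz}+f_1,\label{m1}\\
&w_t+\mathbf u\cdot\nabla w+p_z=\nu_3w_{zz}+\theta+f_2,\label{m2}\\
&\theta_t+\mathbf u\cdot\nabla\theta=Q,\label{m3}\\
&u_x+w_z=0.\label{m4}
\end{align}
Here $(x,z)$ lies in $\Omega=\mathbb R^2$ or $\Omega=\mathbb R^2/\mathbb Z^2$, and $z$ is the vertical coordinate. The unknowns are the velocity $\mathbf u=(u,w)$, the pressure $p$ and the temperature $\theta$. The body force $\mathbf f=(f_1,f_2)$ and the heat source $Q$ are given. We assume
\begin{equation}\label{nu}
\nu_1,\nu_2,\nu_3\ge0,\qquad \nu_1+\nu_3>0.
\end{equation}
The main case is that of \emph{vertical viscosity}, $\nu_1=0$ and $\nu_2=\nu_3>0$.

Global regularity is known for most partially dissipative Boussinesq systems in the plane. Chae \cite{Chae} and Hou and Li \cite{HL} proved it for full viscosity without thermal diffusion. Danchin and Paicu \cite{DP} showed that horizontal viscosity alone is enough (see also \cite{LLT}). Cao and Wu \cite{CW} treated vertical viscosity combined with vertical thermal diffusion (see also \cite{LT}). For vertical viscosity alone, whether smooth solutions stay smooth has remained open; we refer to \cite{ACSWXY} for a discussion of the various cases. The obstacle is that the vorticity is driven by $\theta_x$, and a viscosity acting in $z$ cannot absorb a derivative in $x$.

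In this work we answer the question in the negative for smooth forcing. There are smooth, compactly supported $\mathbf f$ and $Q$ for which the solution of \eqref{m1}--\eqref{m4} with zero initial data blows up in finite time. Since all three coefficients in \eqref{nu} may be positive, deleting the single term $w_{xx}$ from the full viscosity already permits blowup.

Our construction resembles the work of Cao, Guo and Titi \cite{CGT} on convection in tall columns in two respects. The first is the regime: in a column that is much taller than it is wide, $w$ obeys, to leading order, an advection-diffusion equation driven directly by $\theta$. The second is the design of their ``Galerkin-like'' iteration. At each step the velocity equations are solved only approximately, with a temperature that is already known. The temperature equation is kept as an exact linear PDE, so that pointwise bounds for it survive. They use this scheme to prove regularity. We use a similar one to build very thin columns with very small errors, and where they have a Fourier truncation we have a truncated expansion in the width of the column.

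Informally, the singularity forms as follows. Suppose that $w\approx Wx$ in a thin column, with $W$ very large. A horizontal shear $u=Sz$ creates a hyperbolic stagnation point with strain rate $\sqrt{SW}$. This rate can be large even when $S$ is small enough to be supplied by a smooth force. If the shear is confined to a thin horizontal slab, the vertical viscosity keeps $w$ close to $Wx$ while it acts. The strain compresses a weak, smooth temperature perturbation into a front much thinner than the column. A still weaker shear turns the front upright, and buoyancy converts it into a new column with a much larger $W$. Viscosity spreads this column to a height where the temperature vanishes, and the process starts again there.

The strategy of adding ever finer layers, each amplified by its predecessor and corrected until its error can be put into the force, is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{ABC}. For the \emph{inviscid} Boussinesq equations, blowup was obtained with a force of finite regularity in \cite{CLM}, and with smooth forcing by Alp\"oge and Buckmaster \cite{AB}. Chen and Hou \cite{CH} proved inviscid blowup without forcing in the presence of a boundary. We know of no earlier blowup result for the planar Boussinesq equations with second-order vertical viscosity, with or without forcing. We also use two classical devices: regularity with respect to vector fields tangent to a front, and Nash's smoothing between the steps of an iteration \cite{Nash}.

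The remainder of Section \ref{S1} fixes notation and states the theorem. Section \ref{S2} contains three linear estimates. In Section \ref{S3} we show how one column produces the next. Section \ref{S4} passes to the limit and proves the theorem.

\subsection{Preliminaries}
After rescaling $t$, $\mathbf u$, $p$, $\theta$ and the forces by powers of $\nu_1+\nu_3$, we may assume $\nu_1+\nu_3=1$. We then write $\gamma=\nu_2$. All constants may depend on $\gamma$. We use the stream function and the bracket
\[
u=\Psi_z,\qquad w=-\Psi_x,\qquad \{F,F'\}=F_zF'_x-F_xF'_z,
\]
so that $\mathbf u\cdot\nabla F=\{\Psi,F\}$. The \emph{residuals} of a smooth pair $(\Psi,\theta)$ are
\begin{align*}
\mathcal F(\Psi,\theta)&=\Delta\Psi_t+\{\Psi,\Delta\Psi\}-\Psi_{xxzz}-\gamma\Psi_{zzzz}+\theta_x,\\
\mathcal Q(\Psi,\theta)&=\theta_t+\{\Psi,\theta\}.
\end{align*}
Taking the curl turns \eqref{m1}--\eqref{m4} into $\mathcal F=\partial_zf_1-\partial_xf_2$ and $\mathcal Q=Q$. Note that
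\begin{equation}\label{div}
\mathcal F=\partial_x\big(\Psi_{xt}+\{\Psi,\Psi_x\}-\Psi_{xzz}+\theta\big)
+\partial_z\big(\Psi_{zt}+\{\Psi,\Psi_z\}-\gamma\Psi_{zzz}\big).
\end{equation}

We fix an even smooth function $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We also fix a smooth nondecreasing function $\eta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For an integer $k$, the $C^k$ norm includes derivatives in both space and time.

\subsection{Main results}
\begin{definition}
A \emph{strong solution} of \eqref{m1}--\eqref{m4} on a time interval $I$ is a pair $(\mathbf u,\theta)\in C(I;H^3(\Omega))$ that satisfies the equations for some $p$ with $\nabla p\in C(I;L^2(\Omega))$.
\end{definition}

\begin{theorem}\label{main}
Assume \eqref{nu}. There exist $t_*\in(0,\infty)$ and
\[
\mathbf f,\ Q\in C_c^\infty(\Omega\times[0,\infty))
\]
such that \eqref{m1}--\eqref{m4}, with $\mathbf u(0)=0$ and $\theta(0)=0$, has a unique strong solution on $[0,t_*)$, and the following hold.
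\begin{enumerate}[(i)]
\item The solution is supported in a fixed compact set. It extends continuously to $\Omega\times[0,t_*]$, and the extension is smooth except at one point $(0,z_*,t_*)$.
\item There are times $t_n\uparrow t_*$ such that, for every $\alpha\in(0,1)$,
\[
\|\nabla\mathbf u(t_n)\|_{L^2}\to\infty,\qquad
\|\mathbf u(t_n)\|_{C^\alpha(\Omega)}\to\infty,\qquad
\|\theta(t_n)\|_{C^\alpha(\Omega)}\to\infty .
\]
\end{enumerate}
In particular, there is no strong solution on $[0,t_*]$ with these data.
\end{theorem}

\begin{remark}
The theorem excludes every a priori bound of $\mathbf u$ in $H^1$, or of $\mathbf u$ or $\theta$ in a H\"older space, in terms of smooth norms of the initial data and the forces. Both $\mathbf f$ and $Q$ are used in the proof. We do not decide whether blowup can occur with $\mathbf f=0$ and $Q=0$.
\end{remark}

\section{Auxiliary inequalities}\label{S2}
Let $M\ge2$ be a parameter. We write $X\lesssim Y$ if $X\le M^CY$ with $C$ independent of $M$. The exponent $C$ may depend on the number of derivatives involved and on the exponents in the hypotheses. A smooth function is \emph{moderate} if it and each of its derivatives is $\lesssim1$ in absolute value.

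In this section the variables are $(\xi,z,t)$, with $t$ in an interval of length at most $4$. Let $0<\mu(t)\le e^{-4}$ satisfy $\log(1/\mu)\le M$, and set $\rho=(\xi^2+\mu^2)^{1/2}$. For an integer $s$ and $K>0$, we write $F=O_s(K)$ if
\[
|\partial_\xi^i\partial_z^j\partial_t^lF|\lesssim K\rho^{s-i}e^{-m|z|}\qquad\text{for all integers } i,j,l,m\ge0,
\]
with exponents depending on $i,j,l,m$. Set $\partial_\xi^{-1}F=\int_0^\xi F\,d\xi'$. On $|\xi|\le1$, multiplication by a moderate function preserves $O_s(K)$, and
\begin{equation}\label{rules}
\begin{gathered}
\partial_\xi O_s(K)=O_{s-1}(K),\qquad \partial_\xi^{-1}O_s(K)=O_{s+1}(K)\quad(s\ge-1),\\
\{O_s(K),O_{s'}(K')\}=O_{s+s'-1}(KK').
\end{gathered}
\end{equation}
The bracket is taken in $(\xi,z)$. For $s=-1$ the integration costs a factor $C\log(1/\mu)\lesssim1$. If $\mu\le\delta$, then
\begin{equation}\label{gain}
F=O_s(K)\quad\text{implies}\quad F=O_{s-1}(\delta K)\quad\text{on } |\xi|\le2\delta .
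\end{equation}

Given a moderate function $b(z,t)$, put
\begin{equation}\label{L}
L=\partial_t+b\,\partial_z-b_z\,\xi\partial_\xi .
\end{equation}
The first lemma says that transport by $L$ preserves $O_0$, however strong the compression, provided that $\mu$ shrinks at the same rate.

\begin{lemma}\label{transport}
Let $\dot\mu=-\sigma(t)\mu$. Let $0<z_+(t)\le1$, and assume
\[
|b|\le\dot z_+,\qquad -1\le b_z\le\sigma+1\qquad\text{for } |z|\le z_+(t).
\]
Suppose $S=O_0(K)$ on $\mathbb R^2$ and $S=0$ for $|z|\ge z_+(t)$. Then the solution of $LT=S$ with zero initial data is $O_0(K)$, and it vanishes for $|z|\ge z_+(t)$.
\end{lemma}

\begin{proof}
Forward characteristics do not leave $\{|z|\le z_+(t)\}$, which gives the support. Set $Y_{ij}=\rho^i\partial_\xi^i\partial_z^jT$. We have $b_z+L\log\rho=(b_z-\sigma)\mu^2/\rho^2$. Differentiating the equation therefore gives
\[
LY_{ij}=\Big(i(b_z-\sigma)\frac{\mu^2}{\rho^2}-jb_z\Big)Y_{ij}+\rho^i\partial_\xi^i\partial_z^jS+E_{ij},
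\]
where $|E_{ij}|\lesssim\sum_{j'<j}(|Y_{ij'}|+|Y_{i+1,j'}|)$. On the support, the coefficient of $Y_{ij}$ is at most $i+j$. Integration along characteristics and induction on $j$ give $|Y_{ij}|\lesssim K$ for all $i,j$. Time derivatives are then estimated inductively from $T_t=S-bT_z+b_z\xi T_\xi$.
\end{proof}

The next lemma concerns diffusion along lines that cross the front $\xi=0$ with slope $\beta$. It is uniform as the slope tends to zero.

\begin{lemma}\label{tilted}
Let $\mu$ be constant and $|b|+|b_z|+|b_{zz}|\le1$. Let $d(t)\in[\frac12,2]$ be moderate. Let $\beta(t)\in[0,1]$ satisfy $|\partial_t^l\beta|\lesssim\beta+\mu$ for all $l$, and set $D=\partial_z-\beta\partial_\xi$. Suppose $F=O_0(K)$ is supported in $|\xi|\le1$ and vanishes to infinite order at the initial time. Then the solution of
\[
\mathcal Mv:=(L+b_z-dD^2)v=F
\]
with zero initial data satisfies $v=O_0(K)$ and $D^2v=O_0(K)$ on $\mathbb R^2$.
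\end{lemma}

\begin{proof}
The solution is given by the Feynman--Kac formula, whose stochastic flow is affine in $\xi$. It is smooth, and each derivative decays faster than any power of $\xi$ and any exponential in $z$. This justifies the computations below.

Let $s_0=\frac12+1/\log(1/\mu)$. Fix $m$, and in this proof write
\[
\|V\|^2=\int_{\mathbb R^2}\big(|V|^2+||\partial_\xi|^{s_0}V|^2\big)\cosh^2(mz)\,d\xi\,dz .
\]
The operator $|\partial_\xi|^{s_0}$ commutes with $D$, and $|\partial_\xi|^{s_0}\xi\partial_\xi=(\xi\partial_\xi+s_0)|\partial_\xi|^{s_0}$. Hence, if $\mathcal MV=F_1+DF_2$, integration by parts gives
\begin{equation}\label{energy}
\frac d{dt}\|V\|^2+\frac12\|DV\|^2\le C_m\big(\|V\|^2+\|F_1\|^2+\|F_2\|^2\big),
\end{equation}
with $C_m$ independent of $M$.

Let $\mathcal Z=(\xi\partial_\xi,\mu\partial_\xi,\partial_z)$, and for a multi-index $\mathbf n$ let $V_{l,\mathbf n}=\partial_t^l\mathcal Z^{\mathbf n}v$. The fields $\mu\partial_\xi$ and $\partial_z$ commute with $D$, while
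\[
[\xi\partial_\xi,D]=\partial_z-D,\qquad
[\partial_t,D]=-\frac{\dot\beta}{\beta+\mu}\,(\partial_z-D+\mu\partial_\xi).
\]
Thus each commutator with $D$ uses up one field and replaces $D$ by a combination of $D$, $\partial_z$ and $\mu\partial_\xi$. It follows that
\[
\mathcal MV_{l,\mathbf n}=\partial_t^l\mathcal Z^{\mathbf n}F+\sum c\,D^eV_{l',\mathbf n'},
\qquad e\le2,\quad l'\le l,\quad l'+|\mathbf n'|\le l+|\mathbf n| .
\]
The coefficients $c(z,t)$ are moderate, and they depend only on $t$ when $e\ge1$. In the terms with $l'=l$ and $|\mathbf n'|=|\mathbf n|$ we have $e\le1$, and $c$ is a numerical combination of $d$, $b_z$ and $b_{zz}$. These coefficients are bounded independently of $M$.

To estimate the source, let $F'=\partial_t^l\mathcal Z^{\mathbf n}F$. The $L^1_\xi$ norms of $F'$, $F'_\xi$ and $\mu F'_{\xi\xi}$ are $\lesssim Ke^{-(m+1)|z|}$. So the Fourier transform of $F'$ in $\xi$, at frequency $y$, is
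\[
\lesssim Ke^{-(m+1)|z|}\min\{1,|y|^{-1},\mu^{-1}y^{-2}\}.
\]
Since $\mu^{1-2s_0}=e^2$, this gives $\|F'\|\lesssim K$.

We now apply \eqref{energy}, summed over all $\mathbf n$ of a given length, and argue by induction on $l$ and then on $|\mathbf n|$. The top-order terms are handled by Gronwall's inequality, with a constant independent of $M$. The others are controlled by the induction hypothesis, after writing $D^2V=D(DV)$. We obtain
\[
\sup_t\|V_{l,\mathbf n}\|^2+\int\|DV_{l,\mathbf n}\|^2dt\lesssim K^2\qquad\text{for all } l,\mathbf n,m.
\]
The embedding $H^{s_0}(\mathbb R)\subset L^\infty(\mathbb R)$ has norm at most $C(s_0-\frac12)^{-1/2}\lesssim1$. Together with Sobolev's inequality in $z$, it gives $|V_{l,\mathbf n}|\lesssim Ke^{-m|z|}$. This is equivalent to $v=O_0(K)$. The bound for $D^2v$ follows from the equation.
\end{proof}

Finally, we need Aronson's lower bound \cite{Aronson}. If $|b|\le1$, the fundamental solution of $\partial_t+b\partial_z-\partial_z^2$ on $\mathbb R$ is at least
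$c\,(t-t')^{-1/2}\exp(-C|z-z'|^2/(t-t'))$ for $0<t-t'\le1$, with absolute constants $c,C>0$. With Duhamel's formula and the maximum principle, this has the following consequence.

\begin{lemma}\label{lower}
Let $|b|\le1$, $0<h\le1$ and $\frac12\le t''-t'\le1$. Let $Y$ be a bounded smooth solution of $Y_t+bY_z-Y_{zz}=F$ on $\mathbb R\times[t',t'']$, where $F\ge0$ everywhere and $F\ge K$ for $|z|\le h/2$. Then, with an absolute constant $c>0$,
\[
Y(1,t'')\ge cKh-\sup|Y(\cdot,t')| .
\]
\end{lemma}

\section{Construction of approximate solutions}\label{S3}

\subsection{Columns and the inductive step}
\begin{definition}\label{column}
Let $r\ge2$ be an integer and $0<a<1$. A smooth pair $(\Psi,\theta)$ on $\mathbb R^2\times[0,t_0+a]$ has a \emph{column of type $(r,a)$} in the box
\[
B=\{|x|\le a,\ |z-z_0|\le a,\ t_0\le t\le t_0+a\}
\]
if, with $w=-\Psi_x$, the following hold in $B$:
\begin{enumerate}[(i)]
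\item $\theta=0$, and $\Psi=0$ on $x=0$;
\item $|\partial_x^i\partial_z^j\partial_t^lw|\le a^{-1}(x^2+a^{2r})^{-i/2}$ for $i+j+l\le r$;
\item $w_x(0,z_0,t_0)\ge a^{1-r}$.
\end{enumerate}
\end{definition}

The width of the column is $a^r$. The definition does not ask the pair to solve any equation.

\begin{proposition}\label{step}
For every integer $k\ge1$ there is an integer $r=r(k)\ge k+6$ with the following property. For every integer $\hat r\ge2$ there is $a_*(k,\hat r)>0$ such that, if $a\le a_*(k,\hat r)$ and $(\Psi,\theta)$ has a column of type $(r,a)$ in $B$, then there is a pair $(\hat\Psi,\hat\theta)$ with a column of type $(\hat r,\hat a)$ in a box $\hat B\subset B$. Here $\hat a\le a^2$, and $\hat B$ has initial time $\hat t_0>t_0$. On $\mathbb R^2\times[0,\hat t_0+\hat a]$ the two pairs agree outside $B$, and
\begin{gather}
\|\mathcal F(\hat\Psi,\hat\theta)-\mathcal F(\Psi,\theta)\|_{C^k}
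+\|\mathcal Q(\hat\Psi,\hat\theta)-\mathcal Q(\Psi,\theta)\|_{C^k}\le a,\label{res}\\
\|\nabla(\hat\Psi-\Psi)\|_{C^0}+\|\hat\theta-\theta\|_{C^0}\le a.\label{unif}
\end{gather}
Moreover, the values of $\hat\theta(\cdot,\hat t_0)$ differ by at least $\hat a$ at two points whose distance is at most $\hat a^{\hat r}$.
\end{proposition}

The proof occupies the rest of this section. Set $\ell=12k+50$ and
\begin{equation}\label{par}
\begin{gathered}
\lambda=a^{r/(\ell+1)},\quad \epsilon=\lambda^\ell,\quad h=\lambda^2,\quad H=h/a^2,\quad \tau=\lambda^3,\\
\beta_0=\epsilon^{2k+13},\quad \delta=\beta_0^q,\quad A=\delta^{k+5},\quad \hat a=A^2,\\
\hat\epsilon=\hat a^{\hat r}/\lambda,\quad \Lambda=\log(\delta/\hat\epsilon).
\end{gathered}
\end{equation}
The order of the choices matters. We choose $r\ge5(\ell+1)$ in Section \ref{sA}, depending only on $k$. We choose $q\ge4$ in Section \ref{sD}, depending only on $k$ and $\hat r$. The number $a_*$ is chosen last. All parameters in \eqref{par} except $\Lambda$ are then fixed powers of $a$. We may therefore assume that
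\begin{equation}\label{log}
\log(1/\hat\epsilon)\le1/a,
\end{equation}
and that $\exp(-\lambda^{-1/2}/16)$ is smaller than any power of $a$ that we need.

Let $w_0=w(0,z_0,t_0)$, so that $|w_0|\le1/a$. We change variables by
\begin{equation}\label{scale}
\begin{gathered}
x=\lambda x',\qquad z=z_0+w_0(t-t_0)+\lambda z',\qquad t=t_0+\lambda^2t',\\
\Psi'=\Psi+w_0x,\qquad \theta'=\lambda^3\theta .
\end{gathered}
\end{equation}
The residuals keep their form and are multiplied by $\lambda^4$ and $\lambda^5$, respectively. We drop the primes. The region
\[
\mathcal D=\{|x|\le1,\ |z|\le2\lambda^{-1/2},\ 0\le t\le7\}
\]
corresponds to a subset of $B$. In $\mathcal D$ we have $\theta=0$, $\Psi|_{x=0}=0$ and $w(0,0,0)=0$. With $M=1/a$ and $i+j+l\le r$,
\begin{equation}\label{wb}
|\partial_x^i\partial_z^j\partial_t^lw|\lesssim\lambda^{1+j+2l}(x^2+\epsilon^2)^{-i/2},
\qquad W:=w_x(0,0,0)\ge a\lambda/\epsilon .
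\end{equation}

We make three modifications of the pair, all supported in $\mathcal D\cap\{t\ge1\}$. Undoing \eqref{scale} multiplies the $C^k$ norm of a residual by at most $C\lambda^{-2k-5}$. Hence \eqref{res} holds if each modification changes the rescaled residuals by at most $\lambda^{2k+7}$ in $C^k$. We shall use the cutoffs $\zeta_j(z)=\chi(2^j\lambda^{1/2}z)$, $0\le j\le4$. Each $\zeta_j$ equals $1$ on the support of the next.

\subsection{Creation of a stagnation point}\label{sA}
In this subsection $M=1/a$ and $\rho=(x^2+\epsilon^2)^{1/2}$. The exponents in $\lesssim$ depend only on $k$, and not on $r$, $q$ or $\hat r$. Define
\begin{equation}\label{g}
\sigma(t)=\Lambda\,\eta'(t-3),\qquad
g(z,t)=\frac{\sigma(t)}W\,\chi(z/H)\int_0^z\chi(z'/h)\,dz'.
\end{equation}
The function $g$ is odd in $z$ and is supported in $|z|\le2H$, $3\le t\le4$. Our aim is to make the curve $x=g(z,t)$ move with the fluid.

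On the set $\{|x|\le\lambda^5,\ z\in\mathbb R,\ 0\le t\le7\}$ we use the norms
\begin{gather*}
[F]=\max_{i+j+l\le m}\sup|(\rho\partial_x)^i(h\partial_z)^j\partial_t^lF|,\\
\|F\|=[\epsilon^{-1}\rho\cosh(z)F],\qquad \|F\|_1=\|F\|+\|F_z\| .
\end{gather*}
We suppress $m$. In each inequality, the order on the right may exceed the order on the left by a fixed amount. The number of steps below depends only on $k$, so \eqref{wb} is needed only up to an order depending on $k$. We take $r$ larger than that order. During the iteration we replace $\Psi$ by $\zeta_0\Psi$, so that it is defined for all $z$.

Write $\partial_x^{-1}=\int_0^x$. Since $\int_0^1\rho^{-1}dx\lesssim1$ by \eqref{log}, we have
\begin{equation}\label{calc}
\begin{gathered}
{}[F]\lesssim\|F\|,\qquad \|FF'\|\lesssim[F]\,\|F'\|,\qquad \|F_x\|\lesssim\|F/\rho\|,\\
\|\rho^{-1}\partial_x^{-1}F\|\lesssim\|F\|,\qquad \|\partial_x^{-1}F\|\lesssim\lambda^{10}\|F/\rho\| .
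\end{gathered}
\end{equation}
From \eqref{log}, \eqref{wb} and $\Psi=-\partial_x^{-1}w$,
\begin{equation}\label{bg}
[\Psi/\rho]+[\Psi_z/\rho]\lesssim\lambda,\qquad [g]\lesssim\lambda\epsilon .
\end{equation}

We look for a correction $\varphi=P+\phi$, where $\phi=\partial_x^{-1}v$ and
\begin{equation}\label{P}
P=P_v(z,t)=\int_{-\infty}^zg_t\,dz'-(\Psi+\phi)(g(z,t),z,t).
\end{equation}
The function $P_v$ is affine in $v$. It is supported in $|z|\le2H$, $3\le t\le4$, because $g$ is odd and $\Psi+\phi$ vanishes on $x=0$. We have
\[
\Psi(g,z,t)=-g\int_0^1w(sg,z,t)\,ds,\qquad \phi(g,z,t)=g\int_0^1v(sg,z,t)\,ds .
\]
By \eqref{wb}, \eqref{bg} and $w(0,0,0)=0$, we have $[w(sg,z,t)]\lesssim\lambda^2$ on $|z|\le2H$. The first term in \eqref{P} is $\lesssim H\lambda\epsilon\lesssim\lambda^3\epsilon$ in the same norm. Therefore
\begin{equation}\label{Pb}
\|P_0/\rho\|\lesssim\lambda^3,\qquad \|(P_v-P_{\tilde v})/\rho\|\lesssim\lambda\|v-\tilde v\| .
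\end{equation}

By \eqref{div},
\begin{equation}\label{dF}
\mathcal F(\Psi+\varphi,0)-\mathcal F(\Psi,0)=\partial_x\big(v_t-v_{zz}-\mathcal N(v)\big),
\end{equation}
where $\mathcal N=\mathcal N_1+\mathcal N_2+\mathcal N_3$ and
\begin{align*}
\mathcal N_1&=-P_z(\Psi_{xx}+v_x),\\
\mathcal N_2&=-(\Psi_z+\phi_z)v_x+(\Psi_x+v)v_z-\phi_z\Psi_{xx}+v\Psi_{xz},\\
\mathcal N_3&=-\partial_x^{-1}\partial_z\big(\varphi_{zt}-\gamma\varphi_{zzz}+\{\Psi+\varphi,\varphi_z\}+\{\varphi,\Psi_z\}\big).
\end{align*}
Suppose $\|v\|_1,\|\tilde v\|_1\lesssim\lambda^3$. Then \eqref{calc}, \eqref{bg} and \eqref{Pb} give
\begin{equation}\label{Nb}
\begin{aligned}
\|\mathcal N_1(0)\|&\lesssim\lambda^2, & \|\mathcal N_1(v)-\mathcal N_1(\tilde v)\|&\lesssim\|v-\tilde v\|_1,\\
\mathcal N_2(0)&=0, & \|\mathcal N_2(v)-\mathcal N_2(\tilde v)\|&\lesssim\lambda\|v-\tilde v\|_1,\\
\|\mathcal N_3(0)\|&\lesssim\lambda^5, & \|\mathcal N_3(v)-\mathcal N_3(\tilde v)\|&\lesssim\lambda^2\|v-\tilde v\|_1 .
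\end{aligned}
\end{equation}
Indeed, in $\mathcal N_1$ the derivative of $P$ costs $h^{-1}=\lambda^{-2}$, while $[\rho(\Psi_{xx}+v_x)]\lesssim\lambda$. In $\mathcal N_2$ at most one $z$-derivative falls on $v$, and $\|\cdot\|_1$ controls it. In $\mathcal N_3$ the $z$-derivatives cost at most $h^{-4}=\lambda^{-8}$, and $\partial_x^{-1}$ gains $\lambda^{10}$.

For smooth $F$ vanishing for $t\le3$, let $\mathcal HF$ be the solution of $v_t-v_{zz}=F$ that vanishes for $t\le3$. The operator $\mathcal H$ commutes with $\rho\partial_x$, $\partial_z$ and $\partial_t$. With the weight $e^{|z|}$, the heat kernel and its $z$-derivative have $L^1_z$ norms at most $Ct^{-1/2}$ and $L^2_z$ norms at most $Ct^{-3/4}$ for $t\le7$. Hence $\|\mathcal HF\|_1\lesssim\|F\|$. If $F$ is supported in $|z|\le2H$, the Cauchy--Schwarz inequality improves this to
\[
\|\mathcal HF\|_1\lesssim H^{1/2}\|F\|\lesssim\lambda\|F\| .
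\]
The improvement applies to $\mathcal N_1$. Thus the iterates $v_0=0$, $v_{j+1}=\mathcal H\mathcal N(v_j)$ satisfy
\[
\|v_j\|_1\lesssim\lambda^3,\qquad \|v_{j+1}-v_j\|_1\lesssim\lambda^{j+3}.
\]
We stop at $j=(k+2)\ell$ and call the result $v$. By \eqref{Nb},
\begin{equation}\label{vb}
\|v\|_1\lesssim\lambda^3,\qquad \|v_t-v_{zz}-\mathcal N(v)\|\lesssim\epsilon^{k+2}.
\end{equation}

Returning to the original $\Psi$, we set
\[
\Psi_1=\Psi+\chi(2x/\lambda^5)\,\zeta_1(z)\,\varphi .
\]
We estimate the change of $\mathcal F$ in $C^k$ in three regions.
\begin{itemize}
\item Where both cutoffs equal $1$, it is $\lesssim\epsilon$ by \eqref{dF} and \eqref{vb}, since a derivative costs at most $\epsilon^{-1}$.
\item Where $|x|\ge\lambda^5/2$, the derivatives of order at most $k+4$ are $\lesssim\epsilon\lambda^{-5(k+4)}$ for the correction and $\lesssim\lambda^{-5(k+4)}$ for $\Psi$. So the change is $\lesssim\epsilon\lambda^{-10(k+4)}=\lambda^{2k+10}$.
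\item Where $\zeta_1\ne1$, the correction carries the factor $\exp(-\lambda^{-1/2}/2)$, and the change is at most $\epsilon$.
\end{itemize}
The residual $\mathcal Q$ does not change, because $\theta=0$ in $\mathcal D$.

By \eqref{P},
\begin{equation}\label{material}
\Psi_1(g(z,t),z,t)=\int_{-\infty}^zg_t\,dz' .
\end{equation}
The vertical velocity on this curve is $b_1(z,t)=(w-\zeta_1v)(g,z,t)$. For $|z|\le H$ we have $Wg_z=\sigma\chi(z/h)$, and on the curve $|w_x-W|+|v_x|\lesssim\lambda^2/\epsilon$. Hence, by \eqref{wb} and \eqref{vb},
\begin{equation}\label{b1}
\begin{gathered}
|\partial_zb_1-\sigma\chi(z/h)|\lesssim\lambda\quad(|z|\le H),\qquad |b_1(0,t)|\lesssim\lambda h,\\
|b_1|+|\partial_zb_1|+|\partial_z^2b_1|\lesssim\lambda\quad(t\ge4).
\end{gathered}
\end{equation}
In the last bound we used $g=0$ and $|v_{zz}|\lesssim\lambda^3/h$.

We now fix $r=r(k)$ so large that each of the finitely many factors $a^{-C}$ in this subsection is at most $\lambda^{-1/4}$. The change of $\mathcal F$ is then at most $\lambda^{2k+7}$. For $r$ large the same estimates give
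\begin{equation}\label{crude}
|\nabla(\Psi_1-\Psi)|\le\lambda^{5/2},\qquad
\|\Psi_1\|_{C^{k+5}(\mathcal D)}\le\epsilon^{-k-5},\qquad \|g\|_{C^{k+4}}\le\lambda .
\end{equation}

\subsection{Smoothing and tilting}
So far we control only finitely many derivatives of $\Psi_1$. We now smooth it. We also give the curve a very small extra slope, which is removed shortly after $t=4$. With $s(t)=\eta((t-4-\tau)/\tau)$, let
\begin{gather*}
\beta(t)=\eta(t-1)\big((\beta_0+\hat\epsilon)^{1-s(t)}\hat\epsilon^{\,s(t)}-\hat\epsilon\big),\\
G=g+\beta z,\qquad \Gamma=\int_{-\infty}^zg_t\,dz'+\tfrac12\dot\beta z^2 .
\end{gather*}
Then $\Gamma_z=G_t$. Also $\beta=\beta_0$ on $[2,4+\tau]$ and $\beta=0$ for $t\ge4+2\tau$. By \eqref{log},
\begin{equation}\label{beta}
|\partial_t^l\beta|\le C_l(a\tau)^{-l}(\beta+\hat\epsilon)\qquad(t\ge2).
\end{equation}
On $\mathcal D$, the functions $\beta z$ and $\dot\beta z^2$ have $C^{k+4}$ norm at most $\beta_0/\epsilon$.

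Let $\mathcal J$ be a standard mollifier in $(x,z,t)$ at scale $\beta_0$. For $t\le6$, set
\begin{align*}
\Psi_2&=\Psi_1+\eta(t-1)\chi(4x)\zeta_2(z)\,(\mathcal J\Psi_1-\Psi_1),\\
\bar\Psi&=\Psi_2+\chi(4x)\zeta_2(z)\,\big(\Gamma(z,t)-\Psi_2(G(z,t),z,t)\big).
\end{align*}
By \eqref{material}, the last parenthesis equals
\[
\tfrac12\dot\beta z^2+\big(\Psi_1(g,z,t)-\Psi_1(G,z,t)\big)+(\Psi_1-\Psi_2)(G,z,t).
\]
So \eqref{crude} and the mean value theorem give
\begin{equation}\label{close}
\|\bar\Psi-\Psi_1\|_{C^{k+4}}\le C\beta_0\epsilon^{-k-6}=C\epsilon^{k+7}.
\end{equation}
This second modification changes $\mathcal F$ by at most $C\epsilon^2\le\lambda^{2k+7}$ in $C^k$, and it leaves $\mathcal Q$ unchanged.

From now on $M=1/\beta_0$. The exponents in $\lesssim$ may depend on $k$ and $\hat r$, but \emph{not on $q$}. Indeed, $q$ enters the construction so far only through logarithms bounded by \eqref{log} and through $\hat\epsilon\le\beta_0$. On the set where $|x|\le\frac14$, $z\in\operatorname{supp}\zeta_3$ and $2\le t\le6$, we have $\Psi_2=\mathcal J\Psi_1$. Thus $\bar\Psi$, $G$ and $\Gamma$ are moderate there, with derivatives of every order.

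We pass to the coordinates $(\xi,z,t)$, where $\xi=x-G(z,t)$. The bracket keeps its form, and $\partial_x$, $\partial_z$, $\partial_t$ become
\[
\partial_\xi,\qquad D=\partial_z-G_z\partial_\xi,\qquad \partial_t-\{\Gamma,\cdot\}.
\]
For $|\xi|\le\frac18$, $z\in\mathbb R$ and $2\le t\le6$, define the moderate functions
\begin{gather*}
\Phi=\zeta_3\cdot\big(\bar\Psi(\xi+G,z,t)-\Gamma\big),\qquad
\bar\omega=\zeta_3\cdot(\Delta\bar\Psi)(\xi+G,z,t),\\
b(z,t)=-\Phi_\xi(0,z,t).
\end{gather*}
By construction $\Phi=0$ on $\xi=0$. Hence $\Phi_2=\Phi+b\xi$ is $\xi^2$ times a moderate function. Where $\zeta_3=1$, the material derivative of the flow $\bar\Psi$ is $L+\{\Phi_2,\cdot\}$, with $L$ as in \eqref{L}.

By \eqref{crude} and \eqref{close}, $b-\zeta_3b_1$ and its first two $z$-derivatives are at most $\epsilon$. So \eqref{b1} gives
\begin{gather}
|b_z-\sigma\chi(z/h)|\le\lambda^{1/2}\quad(|z|\le H),\qquad |b(0,t)|\le\lambda^{1/2}h,\label{b2}\\
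|b|+|b_z|+|b_{zz}|\le1\quad(t\ge4).\label{b3}
\end{gather}

\subsection{Iteration for the new layer}
We apply Section \ref{S2} on $2\le t\le6$, with
\[
\mu(t)=\delta\exp\Big(-\int_0^t\sigma\Big),\qquad z_+(t)=h\Big(t+2\int_0^t\sigma\Big).
\]
Thus $\mu=\delta$ for $t\le3$, $\mu=\hat\epsilon$ for $t\ge4$, and $2h\le z_+\le H$. By \eqref{b2}, $|b|\le2h\sigma+\lambda^{1/2}(h+H)\le\dot z_+$ for $|z|\le H$, so Lemma \ref{transport} applies. For $t\ge4$ we have $G_z=\beta$, and Lemma \ref{tilted} applies by \eqref{beta} and \eqref{b3}.

Let $\Sigma_j=\{|\xi|\le2^{1-j}\delta\}$ and $\chi_j=\chi(2^j\xi/\delta)$. The new temperature will be produced by the source
\[
S_*=A\,\eta'(t-2)\,\frac\xi\delta\,\chi(z/h).
\]
Where $\zeta_3=1$, adding $(\varphi,T)$ to $(\bar\Psi,0)$ changes $\mathcal F$ by $R(\varphi,T)$ and $\mathcal Q$ by $S_*+S(\varphi,T)$, where
\begin{align*}
R(\varphi,T)&=\mathcal A\varphi+T_\xi+\{\Phi_2+\varphi,\Delta_G\varphi\}+\{\varphi,\bar\omega\},\\
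S(\varphi,T)&=LT+\{\Phi_2+\varphi,T\}-S_* .
\end{align*}
Here
\[
\Delta_G=\partial_\xi^2+D^2,\qquad \mathcal A=L\Delta_G-D^2(\partial_\xi^2+\gamma D^2).
\]
Call a function \emph{localized} if it vanishes to infinite order at $t=2$, and vanishes whenever $t\le4$ and $|z|\ge z_+(t)$. We first invert $\mathcal A$ approximately.

\begin{lemma}\label{inverse}
Let $R=O_{-1}(K)$ on $\Sigma_j$ be localized. There is a localized $\varphi=\mathcal P_jR$, vanishing on $\xi=0$, such that
\[
\varphi=O_1(K),\qquad \mathcal A\varphi-R=O_0(K)\qquad\text{on }\Sigma_{j+1}.
\]
\end{lemma}

\begin{proof}
Let $\kappa(t)=1-\eta((t-4)/\tau)$. We treat $\kappa R$ and $(1-\kappa)R$ separately and take $\varphi=\varphi^{I}+\varphi^{II}$.

On the support of $\kappa R$ we have $G_z\ge\beta_0$, because $g_z\ge0$ for $|z|\le H$ and $g=0$ for $t\ge4$. By \eqref{rules},
\[
\varphi^{I}:=-\frac{\kappa\,\partial_\xi^{-4}R}{G_z^2(1+\gamma G_z^2)}=O_3(K).
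\]
Hence $L\Delta_G\varphi^I=O_1(K)$. In $-D^2(\partial_\xi^2+\gamma D^2)\varphi^I$, the term with four $\xi$-derivatives equals $\kappa R$, and all other terms are $O_0(K)$.

The function $(1-\kappa)R$ is supported in $t\ge4$, where $D=\partial_z-\beta\partial_\xi$. Let $d=(1+\gamma\beta^2)/(1+\beta^2)$, and solve
\begin{equation}\label{veq}
(L+b_z-dD^2)v=(1-\kappa)\chi_j\,\partial_\xi^{-1}R,\qquad v=0\ \text{ for } t\le4 .
\end{equation}
Set $\varphi^{II}=(1+\beta^2)^{-1}\partial_\xi^{-1}v$. By Lemma \ref{tilted}, on $|\xi|\le1$ we have $\varphi^{II}=O_1(K)$ and $\partial_\xi D^2\varphi^{II}=O_0(K)$. Integrating from $\xi=1$, where $\rho\ge1$, we also get $D^2\varphi^{II}=O_0(K)$. Since $D$ commutes with $\partial_\xi$ and $\partial_z$, the function
\[
E=D^2\varphi^{II}-\beta^2\varphi^{II}_{\xi\xi}=\varphi^{II}_{zz}-2\beta\varphi^{II}_{\xi z}
\]
satisfies $E=O_0(K)$ and $D^2E=O_0(K)$. Finally,
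\[
\mathcal A\varphi^{II}=(L-dD^2)v_\xi+LE-\gamma D^2E .
\]
Differentiating \eqref{veq} in $\xi$ shows that the first term on the right equals $(1-\kappa)R$ on $\Sigma_{j+1}$. The other two are $O_0(K)$.
\end{proof}

We now run an iteration that resembles the one in \cite{CGT}. The temperature correction solves a linear transport equation exactly. The velocity correction is then computed approximately from that temperature. Start from $\varphi_0=T_0=0$, write $R_j=R(\varphi_j,T_j)$ and $S_j=S(\varphi_j,T_j)$, and define
\begin{equation}\label{scheme}
\begin{gathered}
LT'=-\chi_jS_j,\quad T'|_{t=2}=0,\qquad \varphi'=-\mathcal P_j(R_j+T'_\xi),\\
T_{j+1}=T_j+T',\qquad \varphi_{j+1}=\varphi_j+\varphi' .
\end{gathered}
\end{equation}
We claim that, on $\Sigma_j$,
\begin{equation}\label{ind}
\varphi_j=O_1(A),\quad T_j=O_0(A),\quad R_j=O_{-1}(A\delta^j),\quad S_j=O_0(A\delta^j).
\end{equation}
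We claim in addition that these four functions are localized, that $\varphi_j=0$ on $\xi=0$, and that $T_j$ and $S_j$ vanish for $|z|\ge z_+(t)$ at all times.

For $j=0$ we have $R_0=0$ and $S_0=-S_*$, so the claim holds. Assume it for $j$. Lemmas \ref{transport} and \ref{inverse} give
\begin{equation}\label{incr}
T'=O_0(A\delta^j),\qquad \varphi'=O_1(A\delta^j),
\end{equation}
with the required vanishing properties. On $\Sigma_{j+1}$,
\begin{align*}
R_{j+1}&=(R_j+T'_\xi+\mathcal A\varphi')+\{\Phi_2,\Delta_G\varphi'\}+\{\varphi',\bar\omega\}\\
&\qquad+\{\varphi_{j+1},\Delta_G\varphi'\}+\{\varphi',\Delta_G\varphi_j\},\\
S_{j+1}&=\{\Phi_2,T'\}+\{\varphi_{j+1},T'\}+\{\varphi',T_j\}.
\end{align*}
The first three terms of $R_{j+1}$ are $O_0(A\delta^j)$, and the last two are $O_{-1}(A^2\delta^j)$. The first term of $S_{j+1}$ is $O_1(A\delta^j)$, and the other two are $O_0(A^2\delta^j)$. Since $A\le\delta$, \eqref{gain} gives \eqref{ind} for $j+1$. The vanishing properties pass to $R_{j+1}$ and $S_{j+1}$ because these are differential expressions. This proves the claim.

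We stop at $N=2(k+1)(k+5)\hat r$. This number does not depend on $q$, and $\delta^N\le\hat\epsilon^{\,k+1}$. Extending $\varphi_N$ and $T_N$ by zero to $t\le2$, we define
\[
\hat\Psi=\bar\Psi+\chi_N(\xi)\zeta_4(z)\varphi_N,\qquad
\hat\theta=\theta+\chi_N(\xi)\zeta_4(z)T_N .
\]

\subsection{Estimates for the new pair}\label{sD}
Only finitely many factors $\beta_0^{-C}$ occur below, and their exponents do not depend on $q$. We fix $q$ so large that each of them is at most $\delta^{-1/4}$.

\subsubsection{Estimate for the residuals}
Where both cutoffs equal $1$, the third modification changes the residuals by $R_N$ and $S_*+S_N$. By \eqref{ind}, their $C^k$ norms are
\[
\lesssim A\delta^N\hat\epsilon^{-k-1}+A\delta^{-1}\lesssim\delta .
\]
Where $\chi_N\ne1$ we have $\rho\ge2^{-N}\delta$. There the modification is $\lesssim A\delta^{-k-4}=\delta$ in $C^{k+4}$. Where $\zeta_4\ne1$ the same bound holds, because of the factor $\exp(-\lambda^{-1/2}/16)$. Since $\bar\Psi$ and $G$ are moderate, the residuals change by $\lesssim\delta$ in $C^k$ everywhere, also in the coordinates $(x,z,t)$. As $\delta^{3/4}\le\lambda^{2k+7}$, we obtain \eqref{res}.

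The third modification changes $\nabla\Psi$ and $\theta$ by $\lesssim A$. Undoing \eqref{scale} multiplies these two changes by $\lambda^{-1}$ and $\lambda^{-3}$. With \eqref{crude} and \eqref{close}, this proves \eqref{unif}.

\subsubsection{Estimate for the temperature gradient}
The first iterate solves $LT_1=\chi_0S_*$. Hence $T_1=0$ on $\xi=0$, $|T_1|\le2A$, and
\[
(L-b_z)\partial_\xi T_1=\partial_\xi(\chi_0S_*).
\]
By \eqref{b2} and $e^\Lambda=\delta/\hat\epsilon$, there is an absolute constant $C$ such that
\begin{equation}\label{Tup}
|\partial_\xi T_1|+|\partial_\xi(\chi_0T_1)|\le CA/\hat\epsilon .
\end{equation}
On $\xi=0$ the source equals $A\delta^{-1}\eta'(t-2)\chi(z/h)\ge0$. For $|z|\le h$, \eqref{b2} gives $|b-\sigma z|\le2\lambda^{1/2}h$. Since $\sigma\ge0$, a backward characteristic starting in $|z|\le h/2$ stays in $|z|\le h$. Along it, $b_z\ge\sigma-\lambda^{1/2}$. Thus, for $4\le t\le6$,
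\begin{equation}\label{Tlow}
\partial_\xi T_1(0,z,t)\ge0\ \text{ for all } z,\qquad
\partial_\xi T_1(0,z,t)\ge\frac A{2\hat\epsilon}\ \text{ for } |z|\le\frac h2 .
\end{equation}
By \eqref{incr}, $T_N-T_1=O_0(A\delta)$, and $|\partial_\xi^2T_N|\lesssim A\hat\epsilon^{-2}$. Taylor's formula gives
\[
T_N(\delta\hat\epsilon,0,5)-T_N(0,0,5)\ge A\delta/4\ge\hat a .
\]
In the original variables the difference is larger by the factor $\lambda^{-3}$, and the two points are at distance $\lambda\delta\hat\epsilon\le\hat a^{\hat r}$. This is the last assertion of the proposition.

\subsubsection{Estimate for $\hat w_x$}
For $t\ge4+2\tau$ we have $G=0$ and $\kappa=0$. By \eqref{scheme} and \eqref{veq}, $-\partial_\xi^2\varphi_1$ then coincides with the solution $Y$ of
\[
(L-dD^2)Y=(1-\kappa)\,\partial_\xi(\chi_0T_1),\qquad Y|_{t=4}=0 .
\]
The maximum principle and \eqref{Tup} give $|Y|\le C\tau A/\hat\epsilon$ at $t=4+2\tau$. After that time $D=\partial_z$ and $d=1$, so the equation restricts to the line $\xi=0$:
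\[
Y_t+bY_z-Y_{zz}=\partial_\xi T_1(0,z,t).
\]
Lemma \ref{lower} and \eqref{Tlow} yield $Y(0,1,5)\ge(ch-C\tau)A/\hat\epsilon$, with absolute constants. Recall that $\tau=\lambda h$. The contribution of $\varphi_N-\varphi_1$ to $\hat w_x$ is $\lesssim A\delta/\hat\epsilon$ by \eqref{incr}. The contribution of $\bar\Psi$ is $\lesssim1\le A\delta/\hat\epsilon$. Hence, for an absolute constant $c'>0$,
\begin{equation}\label{Wnew}
\hat w_x(0,1,5)\ge c'hA/\hat\epsilon .
\end{equation}

\subsubsection{Verification of the new column}
Return to the original variables. Let $(\hat z_0,\hat t_0)$ correspond to $(z,t)=(1,5)$, and let $\hat B$ be the box of size $\hat a$ at this point. Then $\hat B\subset B$, and in the rescaled variables $\hat B$ lies in
\[
\{|x|\le2^{-N}\delta,\ \tfrac12\le z\le\tfrac32,\ 5\le t\le6\}.
\]
On this set $G=\Gamma=0$ and $\chi_N\zeta_4=1$. Moreover $T_N=0$ there, because $z_+\le H<\frac12$. Both $\bar\Psi$ and $\varphi_N$ vanish on $x=0$. This proves (i) of Definition \ref{column}.

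Since $\bar\Psi$ is moderate and $\partial_\xi\varphi_N=O_0(A)$, in the original variables
\[
|\partial_x^i\partial_z^j\partial_t^l\hat w|\lesssim(x^2+\hat a^{2\hat r})^{-i/2}\qquad(i+j+l\le\hat r).
\]
The implied factor is at most $\delta^{-1/4}\le\hat a^{-1}$, which proves (ii). Finally, \eqref{Wnew} becomes
\[
\hat w_x(0,\hat z_0,\hat t_0)\ge c'\lambda A\,\hat a^{-\hat r}\ge\hat a^{1-\hat r},
\]
which is (iii). This completes the proof of Proposition \ref{step}.\qed

\section{Formation of the singularity}\label{S4}

\subsection{Passage to the limit}
Let $\bar a_k=\min\{a_*(k,r(k)),a_*(k,r(k+1))\}$. Take $k_0=1$, a small number $a_0\le\bar a_1$, and $\epsilon_0=a_0^{r(1)}$. The pair
\[
\Psi^{(0)}=-\eta(t)\,\chi(8z)\,\frac{x^2}{2\epsilon_0}\,\chi(x/\epsilon_0),\qquad \theta^{(0)}=0
\]
vanishes at $t=0$ and is supported in $\mathcal K=[-\frac14,\frac14]^2$. If $a_0$ is small, it has a column of type $(r(1),a_0)$ in the box $B_0$ with $z_0=0$ and $t_0=1$.

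Suppose $(\Psi^{(n)},\theta^{(n)})$ has a column of type $(r(k_n),a_n)$ in a box $B_n$ with center height $z_n$ and initial time $t_n$, where $a_n\le\bar a_{k_n}$. Put $k_{n+1}=k_n+1$ if $a_n\le\bar a_{k_n+1}$, and $k_{n+1}=k_n$ otherwise. Proposition \ref{step}, with $k=k_n$ and $\hat r=r(k_{n+1})$, gives the next pair. We have $a_{n+1}\le a_n^2$ and $a_{n+1}\le\bar a_{k_{n+1}}$, so the induction continues. Since $a_n\to0$, we have $k_n\to\infty$.

The boxes $B_n$ decrease to a point $(0,z_*,t_*)$, and $t_n\uparrow t_*$. Every pair is smooth on $\mathbb R^2\times[0,t_*]$, and all pairs after the $n$th agree with it outside $B_n$. They therefore define a pair $(\Psi,\theta)$, supported in $\mathcal K$ and smooth on $\mathbb R^2\times[0,t_*]$ away from $(0,z_*,t_*)$. By \eqref{unif} and $\sum a_n<\infty$, the velocities and temperatures converge uniformly. So $\mathbf u$ and $\theta$ are continuous on $\mathbb R^2\times[0,t_*]$.

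By \eqref{res} and $k_n\to\infty$, the residuals converge in $C^k(\mathbb R^2\times[0,t_*])$ for every $k$. Their limits $F$ and $Q$ are smooth up to $t_*$ and are supported in $\mathcal K$. For $t<t_*$,
\[
\mathcal F(\Psi,\theta)=F,\qquad \mathcal Q(\Psi,\theta)=Q .
\]
By \eqref{div}, $\int F\,dx\,dz=0$. Let $\bar F(z,t)=\int F\,dx$, choose $e\in C_c^\infty(-\frac14,\frac14)$ with $\int e=1$, and set
\[
f_1=e(x)\int_{-\infty}^z\bar F\,dz',\qquad f_2=-\int_{-\infty}^x(F-e\bar F)\,dx' .
\]
Then $\mathbf f$ is smooth up to $t_*$, is supported in $\mathcal K$, and satisfies $\partial_zf_1-\partial_xf_2=F$. The terms of \eqref{m1}--\eqref{m2} other than the pressure thus form a curl-free field supported in $\mathcal K$. So these equations hold for $t<t_*$ with a smooth pressure that vanishes outside $\mathcal K$.

By Borel's lemma, $\mathbf f$ and $Q$ extend smoothly past $t_*$, with compact support in time. All functions are supported in $\mathcal K$, so they may equally be regarded as functions on $\mathbb R^2/\mathbb Z^2$. This gives the solution and the regularity stated in part (i) of Theorem \ref{main}.

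\subsection{Uniqueness and blowup}
Let $(\tilde{\mathbf u},\tilde\theta)$ be the difference between another strong solution with the same data and ours. The viscous terms have a favorable sign, so
\[
\frac d{dt}\big(\|\tilde{\mathbf u}\|_{L^2}^2+\|\tilde\theta\|_{L^2}^2\big)
\le\big(1+2\|\nabla\mathbf u\|_{L^\infty}+\|\nabla\theta\|_{L^\infty}\big)\big(\|\tilde{\mathbf u}\|_{L^2}^2+\|\tilde\theta\|_{L^2}^2\big).
\]
Gronwall's inequality gives uniqueness on $[0,t_*)$.

At time $t_n$ the solution coincides with the $n$th pair. Write $a=a_n$ and $r=r(k_n)$. By (ii) and (iii) of Definition \ref{column},
\[
w_x(x,z,t_n)\ge\tfrac12a^{1-r}\qquad\text{for } |x|\le\tfrac14a^{r+2},\quad |z-z_n|\le\tfrac14a^2 .
\]
This and the last assertion of Proposition \ref{step} give, for $n\ge1$,
\begin{gather*}
\|\nabla\mathbf u(t_n)\|_{L^2}^2\ge\tfrac1{16}a^{6-r},\\
\|\mathbf u(t_n)\|_{C^\alpha(\Omega)}\ge\tfrac18a^{3-\alpha r},\qquad
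\|\theta(t_n)\|_{C^\alpha(\Omega)}\ge a^{1-\alpha r}.
\end{gather*}
Since $a_n\to0$ and $r(k_n)\to\infty$, all three quantities tend to infinity. This proves part (ii) and completes the proof of Theorem \ref{main}.\qed

\end{document}
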